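# Matching size and vertex cover within a factor 2+ε in one random-order pass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-pass algorithm that reads the edges of an arbitrary graph in random order, uses $O_\varepsilon(\log^2 n)$ bits, and estimates both the maximum matching size and the minimum vertex cover size within a factor $2+\varepsilon$. The best previous factor for matching size in polylogarithmic space was $2^{28}$. For vertex cover the constant 2 is optimal: a factor $2-\varepsilon$ requires $\Omega_\varepsilon(\sqrt n)$ bits.

## 1. Introduction

A simple graph $G$ on $[n]$ arrives as a stream of its $m$ edges in uniformly random order. The algorithm knows $n$ but not $m$, and makes one pass. Let $\mu=\mu(G)$ be the maximum matching size and $\tau=\tau(G)$ the minimum vertex cover size, so $\mu\le\tau\le2\mu$. A greedy matching approximates both within a factor 2, but stores up to $n/2$ edges. Can the same factor be approached in polylogarithmic space?

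The known results for estimating $\mu$ in general graphs are as follows.

| Source | Factor | Bits |
|---|---|---|
| Kapralov, Khanna, Sudan [KKS14] | $\operatorname{polylog} n$ | $\operatorname{polylog} n$ |
| Kapralov, Mitrović, Norouzi-Fard, Tardos [KMNT20] | $O(\log^2 n)$ | $O(\log^2 n)$ |
| Farhadi, Hajiaghayi, Monemizadeh [FHM26] | $2^{28}$ | $O(\log^2 n)$ |
| **This paper** | $2+\varepsilon$ | $O_\varepsilon(\log^2 n)$ |

The paper [KMNT20] also obtains a constant factor from independent edge samples. The earlier results transfer to $\tau$ at the cost of another factor 2.

**Theorem 1.** For every $\varepsilon>0$ there is a one-pass algorithm using $O_\varepsilon(\log^2 n)$ bits that, for every simple graph in random order, outputs with probability at least $9/10$ a number $Y$ with
$$\tau(G)\le Y\le(2+\varepsilon)\,\mu(G).$$

Thus $Y$ is a $(2+\varepsilon)$-approximation of both $\mu$ and $\tau$.

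**Theorem 2.** For every $\varepsilon\in(0,1)$, a one-pass random-order algorithm that outputs a number in $[\tau,(2-\varepsilon)\tau]$ with probability at least $2/3$ on every simple graph uses $\Omega_\varepsilon(\sqrt n)$ bits.

Theorem 1 is the main result. Theorem 2 adapts the Max-Cut lower bound of [KKS15]. We do not claim that 2 is optimal for matching size. Our dependence on $1/\varepsilon$ is at least exponential and is not optimized. We use [FHM26] only in the last step, to reduce the space from $O_\varepsilon(\log^3 n)$ to $O_\varepsilon(\log^2 n)$.

### Approach

Monemizadeh, Muthukrishnan, Peng and Sohler [MMPS17] showed how to simulate a local algorithm on a bounded-degree graph in a random-order stream. One samples a constant number of roots, grows their neighbourhoods as edges arrive, and uses the random order to account for the edges that were missed. We apply this idea to graphs of unbounded degree, in two steps.

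First we build a *filter* (Section 4). The vertices that pass it with non-negligible probability induce a bounded-degree graph. The expected number of rejected vertices is at most about twice the size of a fractional matching. The filter is a version of the local greedy procedure of [NO08, YYI09] that never remembers an earlier answer. Like the recursive tests of [KKS14, KMNT20, FHM26], it runs on the stream with a single stack.

Then we grow neighbourhoods of sampled roots through the filter and simulate a greedy process on them (Section 5). Whereas [MMPS17] corrects for missed edges statistically, we run the greedy rounds in reverse stream order, so that missed edges are never needed.

The main difficulty is the cost of the recursion. The tests of [KMNT20, FHM26] keep it cheap by rejecting a vertex once its load reaches a small constant, which loses a large factor. We use a conservation law instead.

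As motivation, consider a continuous idealization. Vertex $v$ is unmatched with probability $q_v$, and advancing its test costs $1+g_v$ per unit of time, where
$$q_v'=-q_v\sum_{u\sim v}q_u,\qquad g_v'=\sum_{u\sim v}q_u(1+g_u).$$
Then $\sum_v q_v(1+g_v)$ is constant, because the terms of its derivative cancel on each edge. So the cost does not grow with the depth of the recursion. Lemma 8 proves the version of this statement that we need for a random permutation.

## 2. Tools for random permutations

Let $\pi$ be a uniformly random ordering of $m$ distinct items. A *routine of length at most $a$* reads consecutive items, decides when to stop from the items it has read, and reads at most $a$ of them.

**Lemma 3 (restarting).** Take routines with length bounds $a_1,\dots,a_k$, where $\sum a_i\le m$. Their transcripts have the same joint law whether they run back to back or on fixed disjoint blocks of lengths $a_1,\dots,a_k$.

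*Proof.* In both experiments, a tuple of complete transcripts consisting of $b$ distinct items has probability $(m-b)!/m!$. ∎

Suppose $f\ge0$ depends on a set of $a$ positions, and $p$ is another position. By symmetry, conditioning on $\pi_p=e$ has the same effect on $f$ as conditioning on $e$ avoiding those $a$ positions. Hence
$$\mathbb E[f\mid\pi_p=e]\le\frac{\mathbb Ef}{1-a/m},\qquad\text{and if } f\le1,\qquad \mathbb E[f\mid\pi_p=e]\ge\mathbb Ef-\frac am.\tag{1}$$

Part (a) of the next lemma is a known Brascamp–Lieb inequality [CLL06, BCLM11]. We include its proof.

**Lemma 4.**

(a) If $f_1,\dots,f_k\ge0$ depend on pairwise disjoint sets of positions, then $\mathbb E\prod f_i\le\prod\|f_i\|_2$.

(b) If $f,g$ depend on disjoint sets of $a,b\le m/2$ positions, then $|\mathrm{Cov}(f,g)|\le\frac{8\sqrt{ab}}m\|f\|_2\|g\|_2$.

*Proof.* (a) By continuity assume $f_i>0$. Let $\mathcal LF(\pi)=\sum_\sigma(F(\sigma\pi)-F(\pi))$, where $\sigma$ ranges over transpositions of two items. Put $F_i=e^{s\mathcal L}f_i^2$, which depends on the same positions as $f_i$, and put $P=\prod F_i^{1/2}$.

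For each $\sigma$ and $\pi$, at most two of the ratios $y_i=F_i(\sigma\pi)/F_i(\pi)$ differ from 1. So AM–GM gives $\frac12\sum(y_i-1)\ge\prod y_i^{1/2}-1$, and
$$\frac d{ds}\mathbb EP=\sum_\sigma\mathbb E\Big[P\cdot\tfrac12\sum_i(y_i-1)\Big]\ge\sum_\sigma\mathbb E[P(\sigma\pi)-P(\pi)]=0.$$
As $s\to\infty$, each $F_i$ tends to $\mathbb Ef_i^2$. This proves (a).

(b) Apply (a) to $1+\zeta f_i$ with centred $f_i$, and compare the terms of order $\zeta^2$. This gives $\mathrm{Var}\sum f_i\le2\sum\mathrm{Var}f_i$ for functions of disjoint position sets.

We may assume $a,b\ge1$. Place $k=\lfloor m/2a\rfloor\ge m/4a$ copies of $f$ and $k'=\lfloor m/2b\rfloor\ge m/4b$ copies of $g$ on disjoint positions. Cauchy–Schwarz for the two sums gives $kk'|\mathrm{Cov}(f,g)|\le2\sqrt{kk'}\|f\|_2\|g\|_2$. ∎

## 3. The cover oracle

Let $\varphi:[n]\to V$ be any map, where $V=[N]$. Identifying vertices with the same image turns $G$ into a multigraph $H$ on $V$. An edge that becomes a loop is omitted from $H$, but still occupies its stream position. We have $\tau(H)\le\tau(G)\le2\mu$. Throughout, $\mu$ without an argument means $\mu(G)$. Degrees and sums over edges of $H$ count multiplicities.

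**Proposition 5.** For every $\delta\in(0,1)$ there is $\mu_0$ with the following property. Suppose $m$ is known and $\mu\ge\mu_0$. Then there is a set $\widehat C\subseteq V$, determined by the stream and auxiliary randomness, such that:

(a) For any $s$ vertices chosen in advance, membership in $\widehat C$ can be computed in one pass with $O_\delta(s\log^2(n+N))$ bits, besides the description of $\varphi$.

(b) $\mathbb E|\widehat C|\le34\mu$.

(c) With probability at least $1-\delta$,
$$\tau(H)-\delta(N+\mu)\le|\widehat C|\le2\mu+\delta(N+\mu).$$

Sections 4 and 5 prove this. The space bound will hold on every execution and every input.

**Parameters.** Put $\alpha=1/20$. Choose $\eta\le\delta^2/100$ with $1/\eta$ an integer. Then choose $t_*>0$ sufficiently small, and finally $\mu_0$ sufficiently large. Note that $m\ge\mu_0$.

In Sections 4 and 5, constants in $O(\cdot)$ depend only on $\eta$. A term $o(1)$ tends to zero as $t_*\to0$ with $\eta$ fixed, uniformly in $G$ and $\varphi$.

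## 4. The filter

Define
$$R_1=1/\eta,\quad R_{j+1}=\lfloor(1+\eta)R_j\rfloor,\quad t_j=R_j/m,\quad\lambda_j=t_j^{1-\alpha},\quad B_j=\lceil\lambda_jm\rceil.$$
Let $J$ be the largest index with $t_J\le t_*$. Since $1+\eta/2\le t_{j+1}/t_j\le1+\eta$, we have $J=O(\log m)$ and $\sum_{i\le j}t_i^c=O(t_j^c)$ for each fixed $c>0$.

> **Test$(v,j)$.** Run Round$(v,1),\dots,$ Round$(v,j-1)$ back to back. Reject at the first round that fails. Accept if none fails.
>
> **Round$(v,j)$.** Perform $R_j$ *probes*, one after another. A probe reads the next item. If that item is an edge $vu$ of $H$, the probe runs Test$(u,j)$ on the following items. If this test accepts, the round fails at once.
>
> The round also fails, by *timeout*, if it has read $B_j$ items, including those read by subcalls, and needs another. Subcalls in progress are then abandoned.

Test$(v,j+1)$ is a routine of length at most $\sum_{i\le j}B_i=O(\lambda_jm)$. Round indices strictly decrease down the stack, and each frame holds a vertex, an index and two counters. So a test uses $O(\log^2(n+N))$ bits.

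The following quantities refer to the actual random-order stream. They are used only in the analysis.

- $q_v(j)$ is the probability that Test$(v,j)$ accepts, and $f_v(j)=q_v(j)-q_v(j+1)$.
- $n_v(j)$ is the expected number of probes begun in round $j$ of Test$(v,j+1)$, not counting those of subcalls.
- $b_v(j)$ is the expected number of items read in that round, including subcalls.
- $c_v(j)=\sum_{i<j}b_v(i)$ is the expected length of Test$(v,j)$.
- $g_v(j)=\frac1m\sum_{vu}c_u(j)$, where the sum is over the edges at $v$.

A round that is not reached contributes zero. Clearly
$$R_jq_v(j+1)\le n_v(j)\le R_jq_v(j),\qquad b_v(j)\le2\lambda_jm\,q_v(j).\tag{2}$$

### 4.1 One probe

Fix $j<J$. In Test$(v,j+1)$, let $E_k$ be the event that probe $k$ of round $j$ is begun, meaning that it reads an item. For an edge $e=vu$, let $\chi$ indicate that this probe is begun and reads $e$. Run Test$(u,j)$ from that point, ignoring the caller's timeout. Let $\mathrm{acc}$ be its acceptance indicator and $\mathrm{len}$ its length.

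**Lemma 6.**
$$m\,\mathbb E[\chi\,\mathrm{acc}]\ge\Pr[E_k]\,q_u(j)-O(\lambda_j),\tag{3}$$
$$m\,\mathbb E[\chi\,\mathrm{acc}]\le\Pr[E_k]\,q_u(j)+O(\lambda_j)\sqrt{q_u(j)},\tag{4}$$
$$m\,\mathbb E[\chi\,\mathrm{len}]\le(1+O(\lambda_j))\Pr[E_k]\,c_u(j)+O(m)\sum_{i<j}\lambda_j^{1/2}\lambda_i^{3/2}\sqrt{q_u(i)}.\tag{5}$$
The same bounds hold for Round$(v,j)$ run on its own.

*Proof.* Consider three routines. The first is the caller, stopped just before probe $k$ reads its item, or at termination if that comes first. It determines $E_k$. The second reads one item. The third is Test$(u,j)$.

By Lemma 3, we may place them on fixed disjoint blocks of sizes $O(\lambda_jm)$, $1$ and $O(\lambda_jm)$. The middle item equals $e$ with probability $1/m$. By (1), removing the conditioning on this event costs a factor $1+O(\lambda_j)$ in the upper bounds, and an additive $O(\lambda_j)$ in the lower bound.

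Now apply Lemma 4(b) to $\mathbf 1_{E_k}$ and $\mathrm{acc}$. Since $\|\mathrm{acc}\|_2=\sqrt{q_u(j)}$, this gives (3) and (4).

For (5), split $\mathrm{len}$ into rounds. The number of items read in round $i$ depends on $O(\lambda_im)$ positions, has mean $b_u(i)$, and has 2-norm at most $B_i\sqrt{q_u(i)}$. Apply Lemma 4(b) to each term. ∎

The events $\{\chi\,\mathrm{acc}=1\}$ for different pairs $(k,e)$ are disjoint. Indeed, each forces the round to fail during probe $k$, by acceptance or by timeout. Conversely, if the round fails, then one of these events or a timeout occurs.

### 4.2 Survivors have bounded degree

Define the decreasing sequence of *active* sets
$$A_j=\{v:q_v(j)\ge t_j^{3\alpha}\}.$$
For any $u\in V$, let $a_u(j)$ be the number of edges from $u$ to $A_j$, and let
$$d_u(j)=\sum_{uv:\ v\in A_j}q_v(j).$$
Then $d_u(j)$ is nonincreasing in $j$, and $a_u(j)\le t_j^{-3\alpha}d_u(j)$.

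**Lemma 7.** For $j\le J$, if $d_u(j)>t_j^{-1-\alpha}$ then $q_u(j)\le d_u(j)^{-2}$.

*Proof.* Let $s_i$ be the probability that Round$(u,i)$, run on its own, does not fail. Each of its probes is begun with probability at least $s_i$. Sum (3) over the probes and over the edges from $u$ to $A_i$. By disjointness,
$$1\ge t_i\big(s_id_u(i)-O(\lambda_i)a_u(i)\big)\ge t_id_u(i)\big(s_i-O(t_i^{1-4\alpha})\big).$$

Put $y=d_u(j)^{-1/(1+\alpha)}<t_j$, and take the 120 largest indices $i$ with $t_i\le y$. They exist because $y\ge m^{-1/(1+\alpha)}$, $t_{120}=O(1/m)$, and $m$ is large.

Each such $i$ satisfies $i<j$, $t_i=\Theta(y)$ and $d_u(i)\ge y^{-1-\alpha}$. Hence $s_i=O(y^\alpha)$. By Lemmas 3 and 4(a),
$$q_u(j)\le\prod_i s_i^{1/2}=O(y^3)\le y^{2+2\alpha}=d_u(j)^{-2}.\qquad∎$$

Splitting into cases according to whether $d_u(j)>t_j^{-1-\alpha}$, we obtain
$$\begin{aligned}
d_u(j)\sqrt{q_u(j)}&\le t_j^{-1-\alpha}&&\text{for all }u,\\
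d_u(j)\le t_j^{-1-\alpha},\quad a_u(j)&\le t_j^{-1-4\alpha}&&\text{for }u\in A_j,\\
d_u(j)\,q_u(j)&\le t_j^{-1+2\alpha}&&\text{for }u\notin A_j.
\end{aligned}\tag{6}$$

Summing (3) in the same way for round $j$ of Test$(v,j+1)$ gives
$$n_v(j)d_v(j)/m\le f_v(j)+O\big(t_j\lambda_ja_v(j)\big).\tag{7}$$

### 4.3 A fractional matching

For an edge $e=uv$ of $H$, let $w_e(j)=q_u(j)q_v(j)$ if $u,v\in A_j$, and $w_e(j)=0$ otherwise. Define
$$x_e=\sum_{j<J}t_j\,w_e(j+1),\qquad|x|=\sum_ex_e.$$

Term $j$ contributes nothing at $v$ unless $v\in A_j$. In that case, by (2), (6) and (7), its contribution is at most
$$t_jq_v(j+1)d_v(j)\le n_v(j)d_v(j)/m\le f_v(j)+O(t_j^{1-5\alpha}).$$
Therefore
$$x_e=o(1),\qquad\sum_{e\ni v}x_e\le1-q_v(J)+o(1),\qquad|x|\le(2+o(1))\mu.\tag{8}$$
The last bound follows by summing the second over a minimum vertex cover of $H$.

### 4.4 The conservation law

**Lemma 8.** For every $j\le J$,
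$$\sum_v(1-q_v(j))\le2(1+\eta)|x|+\eta\mu\le5\mu,\qquad\Psi_j:=\sum_{v\in A_j}q_v(j)g_v(j)\le6\mu,\tag{9}$$
$$|V\setminus A_j|\le10\mu,\qquad\sum_{u\in A_j}a_u(j)\le4\mu t_j^{-1-4\alpha},\qquad\sum_{u\in V}a_u(j)\sqrt{q_u(j)}\le14\mu t_j^{-1-4\alpha}.\tag{10}$$

*Proof.* The inequality $2(1+\eta)|x|+\eta\mu\le5\mu$ follows from (8).

For each $j$, (9) implies (10). An inactive vertex has $1-q_v(j)\ge1/2$, which gives the first bound. The graph $H[A_j]$ has a vertex cover of size at most $2\mu$ and degrees at most $t_j^{-1-4\alpha}$, which gives the second. By (6), each inactive vertex contributes at most $t_j^{-1-4\alpha}$ to the third sum.

We prove (9) by induction. For $j=1$ both left sides vanish. Assume (9) and (10) for all indices up to some $j<J$. We omit the argument $j$, and write $t=t_j$, $\lambda=\lambda_j$ and $A=A_j$.

*Step 1: length of a round.* The expected number of items read by subcalls is $b_v-n_v$. Summing (5) over probes and edges gives
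$$b_v-n_v\le(1+O(\lambda))\,n_vg_v+R_j\,\mathrm{err}_v,\tag{11}$$
where $\mathrm{err}_v=O(1)\sum_{i<j}\lambda^{1/2}\lambda_i^{3/2}\sum_{vu}\sqrt{q_u(i)}$. Since $A\subseteq A_i$, (10) gives
$$\sum_{v\in A}\mathrm{err}_v\le O(\mu)\,\lambda^{1/2}\sum_{i<j}t_i^{\frac32(1-\alpha)-1-4\alpha}=O(\mu t^{1-6\alpha}).\tag{12}$$
Here the exponent of $t_i$ is $0.225>0$.

*Step 2: timeouts.* At a timeout, subcalls have read at least $B_j-R_j\ge\frac12R_jt^{-\alpha}$ items. By Markov's inequality, (2), (11) and (12), the probabilities of a timeout in round $j$, summed over $v\in A$, total at most
$$2t^\alpha\big(2\Psi_j+O(\mu t^{1-6\alpha})\big)=O(\mu t^\alpha).$$

*Step 3: rejections.* Put $S_j=\sum_ew_e(j)$. Use (4) with $\Pr[E_k]\le q_v$ and Step 2, and then (6) and (10):
$$\sum_{v\in A}f_v\le2tS_j+t\sum_{u\notin A}q_ud_u+O(t\lambda)\sum_ua_u\sqrt{q_u}+O(\mu t^\alpha)=2tS_j+O(\mu t^\alpha).$$
The same bound holds at every earlier index. Since $S_1\le m$ and $t_i\le(1+\eta)t_{i-1}$,
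$$\sum_{i\le j}t_iS_i\le R_1+(1+\eta)|x|.$$
A vertex outside $A_j$ had acceptance probability below $t^{3\alpha}$ when it first became inactive. Hence
$$1-q_v(j+1)\le\sum_{i\le j:\ v\in A_i}f_v(i)+t^{3\alpha}\,\mathbf 1[v\notin A_j].$$
Summing over $v$ gives at most $2(1+\eta)|x|+2R_1+o(\mu)$. By the choice of $t_*$ and $\mu_0$, this proves the first part of (9) for $j+1$.

*Step 4: the potential.* We have $g_v(j+1)=g_v+\frac1m\sum_{vu}b_u$ and $q_v(j+1)=q_v-f_v\le q_v$. Exchanging the order of summation,
$$\Psi_{j+1}\le\Psi_j-\sum_{u\in A}f_ug_u+\sum_{u\in V}\frac{b_ud_u}m.\tag{13}$$
Split the last sum into three classes.

- If $u\notin A$, then (2) and (6) give $b_ud_u/m\le2t^\alpha$. These terms total $O(\mu t^\alpha)$.
- If $u\in A$ and $g_u>t^{-3\alpha}$, then (2) and (6) give $b_ud_u/m\le2t^{-2\alpha}q_u\le2t^\alpha q_ug_u$. These terms total at most $2t^\alpha\Psi_j$.
- If $u\in A$ and $g_u\le t^{-3\alpha}$, use (11), (7), and the bounds $n_ud_u/m\le t^{-\alpha}q_u$ and $td_u\le t^{-\alpha}$. They give
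$$\frac{b_ud_u}m\le(1+g_u)f_u+O(t^{2-4\alpha})\,a_u+O(t^{1-2\alpha})\,q_ug_u+t^{-\alpha}\,\mathrm{err}_u.$$
By (9), (10) and (12), the last three terms total $O(\mu t^{1-8\alpha})$.

The terms $f_ug_u$ from the third class are cancelled by the negative sum in (13). This leaves
$$\Psi_{j+1}\le\Psi_j+\sum_uf_u(j)+O(\mu t_j^\alpha).$$
Summing over all indices up to $j$ gives $\Psi_{j+1}\le5\mu+o(\mu)\le6\mu$. ∎

## 5. Growing neighbourhoods through the filter

From now on write $t=t_J$, $q_v=q_v(J)$, $g_v=g_v(J)$ and $A=A_J$. Put
$$z=t^{3\alpha},\qquad D=t^{-1-4\alpha},\qquad r=\lceil t^{-1/2}\rceil,\qquad\rho=2\exp(-t^{-1/5}).$$
By (6), $H[A]$ has maximum degree at most $D$.

A *trial* of $v$ consists of $r$ back-to-back runs of Test$(v,J)$. Its *score* is the fraction of runs that accept. Its length is at most $\Lambda=r\sum_{j<J}B_j$, and $tm\le\Lambda=O(t^{0.45}m)$.

By Lemmas 3 and 4(a) and Hoeffding's lemma, $\mathbb Ee^{\zeta r(\text{score}-q_v)}\le e^{r\zeta^2/4}$ for every real $\zeta$. Taking $\zeta=\pm2z$ gives
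$$\Pr[\,|\text{score}-q_v|\ge z\,]\le2e^{-rz^2}\le\rho.\tag{14}$$

### 5.1 A globally defined near-cover

Let $p_i=(1+\eta)^{i-L}$ for $1\le i\le L$, where $L$ is the least integer for which $p_1\le\eta/D$. Thus $p_L=1$ and $L=O(\log(1/t))$. Divide the stream, in order of arrival, into
$$I_L,\ \text{gap},\ I_{L-1},\ \text{gap},\ \dots,\ I_1,\ \text{gap},\ \text{final block}.$$
Each gap and the final block has length $\Lambda$. Together they occupy an $o(1)$ fraction of the stream.

The sizes of the *windows* $I_i$ are drawn in advance. Take $m-(L+1)\Lambda$ independent labels in $[L]$ with $\Pr[\text{label}=i\mid\text{label}\ge i]=p_i$, and let $|I_i|$ be the number of labels equal to $i$. Conditioned on the contents of the gaps and the final block, the remaining items then lie in independently chosen windows with this law.

Let $\hat q_v$ be the score of a trial of $v$ started at the beginning of the final block. Let the $\xi_v$ be independent and uniform in $[0,1]$. Define
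$$U=\{v:\hat q_v\ge\max(\xi_v,2z)\},\qquad F_0=U\cap A.$$
For $i=1,\dots,L$, call an edge of $H$ in $I_i$ *live* if both its endpoints lie in $F_{i-1}$. Obtain $F_i$ from $F_{i-1}$ by removing the endpoints of these live edges. Set $C=V\setminus F_L$.

**Lemma 9.**

(a) $\mathbb E|C|\le33\mu$.

(b) $|C|\ge\tau(H)-\eta N$ with probability $1-o(1)$.

(c) $\mathbb E(|C|-2\mu)_+\le9\eta(N+\mu)$.

*Proof.* Let $X_v$ be the number of live edges at $v$. They all lie in one window. We first show that
$$\mathbb EX_v\le2,\qquad\mathbb E[X_v(X_v-1)]\le3\eta.\tag{15}$$

Condition on $\xi$ and on the contents of the gaps and the final block. Reveal the sets $I_1,I_2,\dots$ in this order. Let $h_i$ be $p_i$ times the number of window edges at $v$ with both endpoints in $F_{i-1}$.

None of these edges lies in $I_1\cup\dots\cup I_{i-1}$, since it would have been live. So each lies in $I_i$ independently with probability $p_i$. It follows that
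$$\mathbb EX_v=\sum_i\mathbb Eh_i,\qquad\mathbb E[X_v(X_v-1)]\le\sum_i\mathbb Eh_i^2.$$

We have $h_1\le\eta$ and $h_{i+1}\le(1+\eta)h_i$. With conditional probability at least $1-e^{-h_i}$, vertex $v$ is removed at step $i$, and then $h_{i+1}=0$. A vertex is removed at most once, and $he^{-h}\le1-e^{-h}$. Hence
$$Q:=\sum_i\mathbb E[h_ie^{-h_i}]\le1,\qquad\sum_i\mathbb Eh_i\le\eta+(1+\eta)Q\le2.$$
Subtracting $Q$ gives $\sum_i\mathbb E[h_i(1-e^{-h_i})]\le2\eta$. Consequently
$$\sum_i\mathbb Eh_i^2\le\eta^2+(1+\eta)^2\sum_i\mathbb E[h_i^2e^{-h_i}]\le\eta^2+2\eta(1+\eta)^2\le3\eta.$$
This proves (15).

(a) Since $\mathbb E\hat q_v=q_v$, we have $\Pr[\hat q_v<\xi_v]=1-q_v$, and Markov's inequality gives $\Pr[\hat q_v<2z]\le2(1-q_v)$. So Lemma 8 gives $\mathbb E|V\setminus F_0|\le15\mu+10\mu$. Summing (15) over a minimum vertex cover of $H$ shows that the expected number of live edges is at most $4\mu$. Their endpoints add at most $8\mu$.

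(b) The set $F_L$ spans no window edge. Let $\theta=o(1)$ be the fraction of positions outside the windows. If a fixed vertex set spans at least $\eta N$ edges, they all avoid the windows with probability at most $\theta^{\eta N}$. So, except with probability $(2\theta^\eta)^N=o(1)$, the set $C$ covers all but fewer than $\eta N$ edges.

(c) Define $\Phi(S)=|V\setminus S|+2\mu(H[S])$. Adding or removing one vertex changes $\Phi$ by at most 1.

The live edges that meet no other live edge form a matching in $H[F_0]$. There are at most $\sum_vX_v(X_v-1)$ other live edges. Put $U^*=\{v:\xi_v\le q_v\}$. Then
$$|C|\le\Phi(U^*)+|F_0\triangle U^*|+2\sum_vX_v(X_v-1).\tag{16}$$

A vertex can lie in $F_0\triangle U^*$ only if $|\hat q_v-q_v|\ge z$, or $\xi_v\le2z$, or $|\xi_v-q_v|\le z$. So $\mathbb E|F_0\triangle U^*|\le(\rho+4z)N=o(N)$. The memberships in $U^*$ are independent, so $\mathrm{Var}\,\Phi(U^*)\le N$ by the Efron–Stein inequality.

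It remains to bound $\mathbb E\Phi(U^*)$. Choose a maximum matching of $H[U^*]$, and let $y_e$ be the probability that it contains $e$. Regard $x$ and $y$ as vectors on the edges of the simple graph $G$. Then $y$ is a convex combination of matchings of $G$.

The load of $y$ at $v\in V$ is at most $q_v$. By (8), $x+y$ has load at most $1+o(1)$ at each vertex of $H$, and hence at each vertex of $G$.

By Edmonds' theorem [Edm65], a nonnegative vector is a convex combination of matchings if and only if its vertex loads are at most 1 and its weight inside each odd set $S$ is at most $(|S|-1)/2$. We bound the weight of $x+y$ inside an odd set $S\subseteq[n]$ with $|S|\ge3$.

- If $|S|>1/\eta$, the load bound gives at most $(1+o(1))|S|/2$.
- If $|S|\le1/\eta$, then $S$ spans at most $\eta^{-2}$ edges, each with $x_e=o(1)$. The weight is at most $(|S|-1)/2+o(1)$.

Both bounds are at most $(1+2\eta)(|S|-1)/2$. So $(x+y)/(1+2\eta)$ is a convex combination of matchings, and $|x|+|y|\le(1+2\eta)\mu$. By (9),
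$$\mathbb E\Phi(U^*)=\sum_v(1-q_v)+2|y|\le2(1+\eta)(|x|+|y|)+\eta\mu\le(2+8\eta)\mu.$$
Now (15) and (16) give
$$\mathbb E(|C|-2\mu)_+\le8\eta\mu+\sqrt N+o(N)+6\eta N.$$
Since $\sqrt N\le(N+\mu)/\sqrt{\mu_0}$, this proves (c). ∎

### 5.2 Computing membership in one pass

Let $W=\lceil D^{L+3}\rceil$. A *watcher* $(v,i)$ observes the windows $I_i,\dots,I_1$ and acts as follows.

> When an edge $vu$ arrives in $I_k$ with $k\le i$, check whether fewer than $W$ of this watcher's trials are reading the current item. If so, start a trial of $u$ on the following items. If that trial ends with a positive score, create a child watcher $(u,k-1)$.

Different trials run in parallel and may read the same items. The gap after $I_k$ ensures that each child is created before its first window.

On the final block, compute $\hat q_v$ for every vertex that has a watcher, and decide whether $v\in U$. For this it suffices to draw the integer $\lceil r\xi_v\rceil$, once per vertex.

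Call a watcher *free* if its vertex lies in $U$ and none of its children is free. Define $\widehat C$ to be the set of vertices $v$ for which a watcher $(v,L)$, started before the stream, is not free.

**Space.** A trial with positive score reads at least $R_{J-1}\ge tm/2$ items. A watcher runs at most $W$ trials at a time, so it has at most $2W/t$ children. The tree has depth at most $L$, and $t\ge t_*/2$. Thus each root needs $O_\delta(1)$ watchers and simultaneous tests. This proves Proposition 5(a).

**Lemma 10.** $\mathbb E|\widehat C\triangle C|=o(\mu)$.

*Proof.* Fix the window sizes. Imagine starting a trial of $u$ after every window edge $vu$ at $v$, with no limit on their number. Let $Z_v(p)$ be the number of these trials that read position $p$. Call $v\in A$ *bad* if one of the following holds:

1. It has a neighbour in $U\setminus A$.
2. For some window edge $vu$ with $u\in A$, the trial of $u$ after that edge has score zero.
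3. Some window edge $vu$ with $u\in A$ arrives at a position $p$ with $Z_v(p)\ge W$.

*Claim.* If $v\in F_0$ and no bad vertex lies within distance $i$ of $v$ in $H[A]$, then a watcher $(v,i)$ is free exactly when $v\in F_i$.

We use induction on $i$; the case $i=0$ is immediate. Children whose vertex is outside $U$ are not free. Since condition 1 fails, the other children have their vertex in $F_0$. Since conditions 2 and 3 fail, every edge $vu\in I_k$ with $k\le i$ and $u\in F_0$ creates a child $(u,k-1)$. By induction, that child is free exactly when $u\in F_{k-1}$. So the watcher is free exactly when, for all $k\le i$, no edge of $I_k$ joins $v$ to $F_{k-1}$. This is equivalent to $v\in F_i$, which proves the claim.

We now bound the expected number of bad vertices of each kind.

*Condition 1.* For $u\notin A$ we have $q_u<z$. By (14) and a union bound over the $r$ runs,
$$\Pr[u\in U]\le\min(\rho,rq_u)\le\sqrt{\rho rq_u}.$$
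By (10), the expected count is at most $14\mu D\sqrt{\rho r}$.

*Condition 2.* By (10), there are at most $4\mu D$ pairs of an edge of $H[A]$ and one of its endpoints. By (1) and (14), each gives score zero with probability at most $2\rho$. The expected count is at most $8\mu D\rho$.

*Condition 3.* Let $T_u$ be the length of a trial of $u$. By Lemma 3, $\mathbb ET_u=rc_u(J)$. By (1),
$$\mathbb EZ_v(p)\le\sum_{p'<p}\sum_{vu}\frac2m\Pr[T_u\ge p-p']\le2rg_v.$$
The value $Z_v(p)$ is determined by the items before $p$. At a window position, at least $\Lambda\ge tm$ items are unread. So, given the past, item $p$ joins $v$ to $A$ with probability at most $D/(tm)$.

By Markov's inequality and a sum over $p$, condition 3 holds at $v$ with probability at most $2rg_vD/(tW)$. By (9), $\sum_{v\in A}g_v\le6\mu/z$. The expected count is therefore at most $12\mu rD/(ztW)$.

Each bad vertex lies within distance $L$ of at most $2D^L$ vertices of $H[A]$. Vertices outside $U$ belong to both $C$ and $\widehat C$, and $\mathbb E|U\setminus A|\le10\mu\rho$. Hence
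$$\mathbb E|\widehat C\triangle C|\le10\mu\rho+2D^L\mu\Big(14D\sqrt{\rho r}+8D\rho+\frac{12rD}{ztW}\Big).$$
We have $D^L=\exp(O(\log^2(1/t)))$ and $\rho=2\exp(-t^{-1/5})$. Also $rD/(zt)=O(t^{-2.85})$ and $D^L/W\le t^{3.6}$. So the right side is $o(\mu)$. ∎

Lemmas 9(a) and 10 give Proposition 5(b). Lemmas 9(b), 9(c) and 10, with Markov's inequality and $\eta\le\delta^2/100$, give Proposition 5(c).

## 6. Proof of Theorem 1

We use a theorem of Erdős and Gallai [EG61]: every graph $G$ has a vertex set $S$ with
$$|S|\le2\tau(G),\qquad\tau(G[S])=\tau(G).\tag{17}$$
This is their bound of $2\tau$ on the order of a $\tau$-critical graph without isolated vertices.

Let $\gamma$ be a sufficiently small constant multiple of $\min(\varepsilon,1)$. In parallel with everything else, run the greedy matching algorithm, and abandon it if its size exceeds a large constant depending on $\varepsilon$. If it is not abandoned, output twice its size. Otherwise $\mu$ exceeds that constant, which we assume from now on.

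### Step 1: known $m$

We hash the vertices into buckets, as in [CCE+16]. For each power of two $N\le n/\gamma$, which we call a *scale*, choose a pairwise independent uniform hash function $\varphi:[n]\to[N]$. Let $H_N$ and $\widehat C_N$ be the multigraph and the set from Proposition 5.

Sample $s$ independent uniform vertices of $[N]$. Let $Y_N$ be $N$ times the fraction of them that lie in $\widehat C_N$. Call $N$ *heavy* if $Y_N\ge\gamma N$. Return $Y_N$ for the largest heavy scale, or zero if there is none.

Let $N^*$ be the power of two in $(\tau/(4\gamma),\,\tau/(2\gamma)]$.

By Proposition 5(b) and Markov's inequality, the scale $2^kN^*$ is heavy with probability at most $136\cdot2^{-k}$. So with probability at least $0.99$, no scale with $k\ge15$ is heavy.

Now consider the scales with $0\le k\le14$. They satisfy $N\le2^{13}\tau/\gamma$. Choose $\delta$ small and $s$ large in terms of $\gamma$. By Proposition 5(c) and Chebyshev's inequality, with probability at least $0.99$ all of them satisfy
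$$\tau(H_N)-\gamma\tau\le Y_N\le2\mu+\gamma\tau.$$

Take $S$ from (17). Let $\kappa_N$ be the number of vertices of $S$ that share a bucket with another vertex of $S$. The subgraph induced by the remaining vertices of $S$ embeds in $H_N$, so $\tau(H_N)\ge\tau-\kappa_N$.

We have $\mathbb E\kappa_N\le4\tau^2/N$, and these bounds sum to at most $32\gamma\tau$ over the fifteen scales. So with probability at least $0.99$, each $\kappa_N$ is at most $3200\gamma\tau$.

When all three events hold, $Y_{N^*}\ge\tau/2\ge\gamma N^*$, so $N^*$ is heavy. The returned value then lies in
$$[(1-3201\gamma)\tau,\ (2+2\gamma)\mu].\tag{18}$$
This has probability at least $0.97$. The same proof applies if we run any subset of the scales that contains $N^*$. Each scale uses $O_\varepsilon(\log^2n)$ bits.

### Step 2: unknown $m$

Fix $\theta>0$ small in terms of $\gamma$. For each integer $M$ of the form $\lceil(1+\theta)^k\rceil$, run Step 1 on the positions in $(2\theta M,M]$. Skip instances that are too short for the parameters to be defined. Only $O_\theta(1)$ instances are active at any time. Keep the answer of the last instance that finishes.

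That instance is determined by $m$, and it omits at most $4\theta m$ fixed positions. Conditioned on the graph $G'$ that it reads, its input is in uniformly random order.

The probability that some subset of $S$ spans at least $\gamma\tau$ edges, all of them omitted, is at most $4^\tau(4\theta)^{\gamma\tau}$. For small $\theta$ this is at most $0.01$. Outside this event, every vertex cover of $G'$ misses fewer than $\gamma\tau$ edges of $G[S]$. Hence
$$\tau(G')\ge(1-\gamma)\tau,\qquad\mu/4\le\mu(G')\le\mu.$$

Apply (18) to $G'$, and divide the answer by $(1-\gamma)(1-3201\gamma)$. The result satisfies $\tau\le Y\le(2+\varepsilon)\mu$ with probability at least $0.96$. With all scales running, the space is $O_\varepsilon(\log^3n)$ bits.

### Step 3: removing one logarithm

We use [FHM26, Theorem 1.1]. It gives an absolute constant $C_0$ and a one-pass algorithm using $O(\log^2n)$ bits that, for every simple graph in random order, outputs a number in $[\mu/C_0,\mu]$ with probability at least $2/3$.

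Instance $M$ first runs this algorithm on $K$ disjoint segments of $(\theta M,2\theta M]$, each of length $\lfloor\theta M/(2K)\rfloor$, and takes the median. Here $K$ is a large absolute constant.

Consider the last instance that finishes. The number of edges of a fixed maximum matching in a segment is hypergeometric with mean $\Omega_\varepsilon(\mu)$. Since $\mu$ is large, with probability at least $0.99$ every segment has matching number between $\Omega_\varepsilon(\mu)$ and $\mu$.

Given their edge sets, the segments have independent uniform orders. So, except with a further probability $0.01$, the median determines $\tau$ up to a known factor $O_\varepsilon(1)$.

The instance then runs only the $O_\varepsilon(1)$ scales that could equal $N^*$ given this median. Conditioned on $G'$ and on the earlier segments, the order of $G'$ is still uniform, so Steps 1 and 2 apply. The space is $O_\varepsilon(\log^2n)$ bits, and the success probability is at least $0.94$. ∎

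## 7. Proof of Theorem 2

We compare sparse random graphs with sparse random bipartite graphs, as in [KKS15]. We bound the divergence of the memory state one step at a time, as in [JT19]. Constants in this section depend on $\varepsilon$.

Assume $n=2k$, leaving one vertex isolated if $n$ is odd. The vertices are the pairs $(i,a)\in[k]\times\{\pm1\}$. Let $\Omega$ be the set of edges $\{(i,a),(j,b)\}$ with $i\ne j$. For $\sigma\in\{\pm1\}^k$, call such an edge *crossing* if $ab\sigma_i\sigma_j=-1$. Exactly half of $\Omega$ is crossing, and the crossing edges form a bipartite graph.

Let $T=cn$ for a large integer constant $c$. Consider three streams of length $T$:

- $P_1$ picks $\sigma$ uniformly and samples crossing edges without replacement.
- $P_0$ samples edges of $\Omega$ without replacement.
- $Q$ samples edges of $\Omega$ with replacement.

Both $P_1$ and $P_0$ give simple graphs in random order. Under $P_1$, $\tau\le n/2$.

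Under $P_0$, a fixed set of at least $\varepsilon n/2$ vertices is independent with probability at most $\exp(-\Omega(\varepsilon^2T))$. For large $c$, a union bound gives $\tau>(2-\varepsilon)n/2$ with probability $1-o(1)$.

So the algorithm distinguishes $P_1$ from $P_0$ with advantage at least $1/3-o(1)$. Fix its coins so as to keep this advantage, and extend its transitions arbitrarily to streams with repeated edges. Suppose it uses $s\ge1$ bits.

Let $P$ be $P_0$ or $P_1$. By the chain rule and data processing, one step increases the KL divergence between the laws of the state under $P$ and under $Q$ by at most
$$\mathbb E_w\,\mathrm{KL}\big(P(\text{next edge}\mid w)\,\big\|\,\mathrm{Unif}(\Omega)\big),$$
where $w$ is the current state under $P$.

Let $X$ be the set of edges read so far. Given $X$, and also $\sigma$ in the case of $P_1$, the next edge equals $e=\{(i,a),(j,b)\}$ with probability
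$$\frac{1-ab\sigma_i\sigma_j-2\cdot\mathbf 1[e\in X]}{|\Omega|-2|X|}\ \text{ under }P_1,\qquad\frac{1-\mathbf 1[e\in X]}{|\Omega|-|X|}\ \text{ under }P_0.$$
The denominators are fixed at each step. KL divergence is at most $\chi^2$ divergence, which is the variance of the density. So the divergence at state $w$ is at most
$$O(n^{-2})\Big(\sum_{i<j}\mathbb E[\sigma_i\sigma_j\mid w]^2+\sum_e\Pr[e\in X\mid w]^2\Big),\tag{19}$$
with the first sum absent for $P_0$. Put $p=P(w)$ and $\beta=1+\ln(1/p)$.

The level-2 inequality [O'D14, Chapter 9] states that a function $f:\{\pm1\}^k\to[0,1]$ with mean $p$ satisfies $\sum_{i<j}\mathbb E[f\sigma_i\sigma_j]^2=O(p^2\beta^2)$. Applied to $f(\sigma)=P(w\mid\sigma)$, it bounds the first sum in (19) by $O(\beta^2)$.

The second sum equals $\mathbb E|X\cap X'|$ for two independent runs, both conditioned on state $w$. Without the conditioning, counting the subsets of $X$ that lie in $X'$ gives
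$$\mathbb E\,2^{|X\cap X'|}\le(1+2T/|\Omega|)^T=O(1).$$
With the conditioning, this expectation is $O(p^{-2})$. By Jensen's inequality, the second sum is $O(\beta)$.

There are at most $2^s$ states, so $\mathbb E_w\beta^2=O(s^2)$. Summing over the $T$ steps, the final state under either $P_0$ or $P_1$ has divergence $O(s^2/n)$ from the final state under $Q$. By Pinsker's inequality and the triangle inequality, the advantage is $O(s/\sqrt n)$. Hence $s=\Omega(\sqrt n)$. ∎
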